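\documentclass[11pt]{amsart}
\usepackage{fullpage,hyperref,enumitem}
\usepackage{amssymb,amsmath,amsthm,mathtools}

\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem*{rmks}{Remarks}
\newtheorem*{open}{Open problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\ad}{ad}
\newcommand{\ph}{\varphi}
\newcommand{\epsi}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\norm}[1]{\lVert #1\rVert}

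\begin{document}
\title{The exponent in Gromov's problem on Lipschitz homotopies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  Manin proved that homotopic $L$-Lipschitz maps from a finite complex $X$ to a
  simply connected finite complex $Y$ are joined by an $O(L^p)$-Lipschitz
  homotopy, for an unspecified $p=p(X,Y)$.  We give an explicit exponent which is
  linear in the Betti numbers of $X$.  This order of growth is optimal for every
  target and in every dimension, except in the cases where $p=1$ was known.  If
  $Y$ is rationally hyperbolic, it remains optimal when one only measures the maps
  through which the homotopy passes.  This disproves Gromov's conjecture that the
  latter exponent depends only on $Y$.  Among formal targets, the conjecture holds
  exactly for the rationally elliptic ones, and then with a bound which is linear
  up to logarithms.
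\end{abstract}
\maketitle

\section{Introduction}

Two maps can be homotopic for reasons which give no hint of what a homotopy looks
like.  In \cite{GrQHT}, Gromov proposed to measure this by asking how much the
Lipschitz constant must rise on the way from one map to the other.  For simply
connected targets he expected a polynomial answer, and Manin \cite{PCDF} confirmed
this using his shadowing principle, which turns estimates on differential forms
into estimates on maps.

This paper is about the degree of the polynomial.  For nullhomotopies the degree
is at most $2$.  For general homotopies it turns out to be an arithmetic quantity.
Finding a homotopy involves solving integer linear systems whose size is
determined by the cohomology of the domain, and a large system can be very close
to singular.

\subsection{Gromov's conjecture}

The \emph{thickness} of a homotopy $X \times [0,1] \to Y$ is the supremum of the
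Lipschitz constants of its time slices, and its \emph{length} is the supremum of
the Lipschitz constants of its tracks $\{x\} \times [0,1] \to Y$.

\begin{thm*}[Manin \cite{PCDF}]
  Let $X$ and $Y$ be finite complexes, with $Y$ simply connected.  For some
  $C=C(X,Y)$ and $p=p(X,Y)$, homotopic $L$-Lipschitz maps $X \to Y$ are joined by
  a homotopy of length $C$ and thickness $C(L+1)^p$.  For nullhomotopic maps one
  can take $p=2$.
\end{thm*}

The proof does not give an explicit $p$, and it leaves open the following form of
the conjecture, which is the one recorded in \cite{CMW}.

\begin{conj}[Gromov]
  Homotopic $L$-Lipschitz maps $X \to Y$ are joined by a homotopy of thickness
  $O(L^p)$, where $p$ depends only on the rational homotopy type of $Y$.
\end{conj}

Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} constructed
$O(L)$-Lipschitz homotopies when $Y$ is a rational H-space through the dimension
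of $X$.  Much of the later work concerns nullhomotopies, which are linear for
scalable targets \cite{scal} and linear up to logarithms for formal ones
\cite{BGM}.  The results closest to ours are due to Block, Manin and Weinberger
\cite{BMW}.  They obtained linear thickness for general homotopies when $Y$ is
both scalable and \emph{two-stage}, that is, rationally the fiber of a map between
products of Eilenberg--MacLane spaces.  They also found homotopic maps
$\mathbb{C}P^2 \times S^3 \to S^3 \vee S^3$ which require thickness
$\Omega(L^{4/3})$.  Thus $p$ cannot always be $1$, but this left room for a
universal exponent.

\subsection{Main results}

Throughout, $Y$ is a simply connected finite complex with Postnikov stages $Y_k$.
For $f:X \to Y$, let $r_k(f)$ be the rank of the image of the homomorphism
\[\pi_1(\Map(X,Y_{k-1}),f) \to H^k(X;\pi_k(Y))\]
which gives the obstruction to lifting a self-homotopy of $f$ to $Y_k$.  Then
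\[r(f):=\sum_k r_k(f) \leq \sum_k b_k(X)\rk\pi_k(Y).\]

\begin{thmA} \label{A}
  Let $X$ be a finite complex of dimension $n$.  There is a constant $C(X,Y)$ such
  that any homotopic $L$-Lipschitz maps $f,g:X \to Y$ are joined by a homotopy of
  length $C$ and thickness
  \[C(L+1)^{2+n!\,r(f)}.\]
\end{thmA}

Since $r(f)=0$ when $f$ is nullhomotopic, this contains both parts of Manin's
theorem.

To discuss sharpness, let $\lambda(X,Y)$ be the infimum of the $p$ for which
homotopic $L$-Lipschitz maps $X \to Y$ always have $O(L^p)$-Lipschitz homotopies.
Define $\theta(X,Y) \leq \lambda(X,Y)$ in the same way using thickness alone.  Let
$\lambda_Y(n,b)$ and $\theta_Y(n,b)$ be the suprema of these exponents over all
$X$ of dimension at most $n$ and total Betti number at most $b$.  By Theorem
\ref{A}, both are $O(b)$ for fixed $Y$ and $n$.

\begin{thmA} \label{B}
  If the rational Hurewicz map of $Y$ is injective in degrees at most $n$, then
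  $\lambda_Y(n,b) \leq 1$.  In every other case, $\lambda_Y(n,b)=\Theta(b)$ as
  $b \to \infty$.
\end{thmA}

The first statement is the theorem of \cite{CDMW}.  The second shows that, beyond
the range of that theorem, there is never an exponent independent of $X$.  Lower
bounds on thickness are harder, since the homotopy may now move arbitrarily
slowly.  Recall that $Y$ is \emph{rationally elliptic} if $\pi_*(Y) \otimes \QQ$
is finite-dimensional, and \emph{rationally hyperbolic} otherwise.

\begin{thmA} \label{C}
  \leavevmode
  \begin{enumerate}[label={(\roman*)}]
  \item If $Y$ is rationally hyperbolic, then $\theta_Y(n,b)=\Theta(b)$ for every
    sufficiently large $n$.  For $Y=S^3 \vee S^3$ this holds exactly when
    $n \geq 7$.
  \item If $Y$ is rationally elliptic and formal, then for every finite $X$,
    homotopic $L$-Lipschitz maps $X \to Y$ are joined by a homotopy of thickness
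    $O(L(\log L)^c)$, where $c=c(Y,\dim X)$.
  \end{enumerate}
\end{thmA}

So Gromov's conjecture fails for every hyperbolic target, even if $p$ is allowed
to depend on $\dim X$.  For formal targets, such as K\"ahler manifolds, it holds
if and only if the target is elliptic.  Without formality there is an intermediate
behavior.

\begin{thmA} \label{D}
  If $Y$ is two-stage, then $\theta(X,Y) \leq 4/3$ for every $X$.  There is a
  closed two-stage manifold $Y$ with
  $\theta(\mathbb{C}P^2 \times S^3 \times S^3,Y) \geq 12/11$.
\end{thmA}

The upper bound is easy and should be compared with the scalable case treated in
\cite{BMW}.  The example gives a negative answer to the question, asked there, of
whether the linear bounds for rational H-spaces extend to two-stage spaces.

\subsection{Methods}

The proof of Theorem \ref{A} follows the plan of \cite[\S5.2]{PCDF} and
\cite{IRMC}: build an algebraic homotopy degree by degree, and cancel obstructions
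using self-homotopies.  The new ingredient is to control the \emph{product} of the
sizes of a spanning family of integral self-homotopies.  By Minkowski's theorem,
each linear condition then costs only a fixed power of $L$.

Theorem \ref{B} comes from encoding a recursion $b_j=L^ab_{j-1}$ in cup products.
A similar use of linear systems gives Bridson and Riley's nilpotent groups with
conjugator length of high degree \cite{BR}.

The starting point for Theorem \ref{C}(i) is the example of \cite{BMW}.
Algebraically, a homotopy class in that example can be pictured as a parabola
$y^2-\epsi z=1$, on which $|z|$ must reach $1/|\epsi|$ between $y=1$ and $y=-1$.
We find a substitute for this parabola in every hyperbolic target, using a rank
condition on matrices.  The parameter $\epsi$ is a degree, so it is not small.  We
make it small by tensoring the cohomology of the domain with a number field of
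degree $m$.  This does not change the dimension, and a nonzero algebraic integer
of height $L$ can have a real conjugate as small as $L^{1-m}$.

\subsection{The remaining cases}

We do not claim that the coefficient $n!$ is sharp.  Also, while Theorem \ref{B}
covers every target, our results on thickness do not.  The proof of Theorem
\ref{C}(i) applies whenever the homotopy Lie algebra satisfies condition $(*)$ of
\S\ref{S:thick}, and this includes some elliptic spaces.

\begin{open}
  Decide Gromov's conjecture for the elliptic spaces which are not two-stage and
  do not satisfy $(*)$.  All of these are non-formal.
\end{open}

\subsection{Structure of the paper}

Sections 2 and 3 collect the geometric and algebraic tools.  Theorem \ref{A} is
proved in Section 4, Theorems \ref{B} and \ref{C}(i) in Section 5, and Theorems
\ref{C}(ii) and \ref{D} in Section 6.

\section{Geometric preliminaries}

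\subsection{Conventions and antidifferentiation}

Complexes are connected and carry piecewise linear metrics.  Homotopy equivalent
finite complexes are Lipschitz homotopy equivalent, so we may give $X$ the
standard simplexwise metric and thicken $Y$ to a compact domain in Euclidean
space.  We assume $L \geq 2$.  Constants implicit in $\lesssim$ may depend on the
spaces and on fixed auxiliary choices, but not on $L$ or on the maps.

By mollification, an $L$-Lipschitz map is joined to a simplexwise smooth one by a
homotopy of length $\lesssim 1$ and thickness $\lesssim L$.  A homotopy between
smooth maps can be smoothed while changing its Lipschitz constant, or its
thickness, by a bounded factor; for thickness, smooth a finely spaced sequence of
slices and interpolate.  We therefore work with smooth maps and homotopies.  We
write $\Omega^*Z$ for the simplexwise smooth forms on $Z$, with the supremum norm.

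\begin{lem}[{\cite[Lemma 2.2]{PCDF}}] \label{lem:P}
  For a finite simplicial pair $(Z,A)$ there is a bounded linear operator
  $P:d\Omega^*(Z,A) \to \Omega^*(Z,A)$ with $dP=\id$.
\end{lem}

Linearity is not stated in \cite{PCDF}, but the primitive constructed there is
linear once one fixes a linear right inverse of the simplicial coboundary.

\subsection{Shadows}

Fix a real minimal model $m_Y:\MM=\bigwedge V \to \Omega^*Y$, where
$V_k=\Hom(\pi_k(Y),\RR)$, obtained from a rational one by extension of scalars.
Fix a rational basis of $V$, whose elements we call \emph{generators}.  Let
$\MM(k)$ be the subalgebra generated in degrees at most $k$.  An \emph{algebraic
map} on $Z$ is a DGA homomorphism $\ph:\MM \to \Omega^*Z$.  Its \emph{dilatation}
is the maximum over generators
\[\Dil(\ph)=\max_v \norm{\ph(v)}^{1/\deg v}.\]
An \emph{algebraic homotopy} is an algebraic map $\Phi$ on $Z \times [0,1]$ which
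is smooth on each prism.  We write $\Phi=\ph_t+dt \wedge \eta_t$.  The
\emph{slices} $\ph_t$ are algebraic maps, $\eta_t$ is a $\ph_t$-derivation of
degree $-1$, and
\begin{equation} \label{eq:flow}
  \dot\ph_t=d\eta_t+\eta_td.
\end{equation}
We reparametrize concatenations so that they are smooth.  Homotopies which are
polynomial in $t$ give the same homotopy classes of maps and of homotopies, since
$\Omega^*Z \otimes \bigwedge(t,dt) \to \Omega^*(Z \times [0,1])$ is a
quasi-isomorphism, also relative to the ends.

\begin{thm}[Shadowing principle {\cite[Theorem 4.1]{PCDF}}] \label{thm:shadow}
  Let $(Z,A)$ be a simplicial pair with the standard metric.  Let $F:Z \to Y$ be
  $R$-Lipschitz on $A$, where $R \geq 1$, and let $\ph$ be an algebraic map with
  $\Dil(\ph) \leq R$ which is homotopic rel $A$ to $F^*m_Y$.  Then $F$ is
  homotopic rel $A$ to a $CR$-Lipschitz map $G$, and $G^*m_Y$ is joined to $\ph$
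  by an algebraic homotopy of dilatation at most $CR$.  The constant depends only
  on $\dim Z$, on $Y$, and on the choices made above.
\end{thm}

Our lower bounds use this in the following form.

\begin{lem} \label{lem:reduce}
  Let $\ph_0,\ph_1$ be algebraic maps on $X$ of dilatation $\lesssim L$, both
  homotopic to $f^*m_Y$ for some $f:X \to Y$.  Then there are homotopic
  $O(L)$-Lipschitz maps $f_0,f_1:X \to Y$ with the following property.  If they
  have a homotopy of thickness $R$, then $\ph_0$ and $\ph_1$ have an algebraic
  homotopy $\Phi$ whose slices have dilatation $\lesssim R+L$.  If they have an
  $R$-Lipschitz homotopy, then one can arrange that $\Dil(\Phi) \lesssim R+L$.
\end{lem}
\begin{proof}
  Apply Theorem \ref{thm:shadow} to $f$ and $\ph_i$ to get $f_i$.  Concatenate the
  pullback of the given homotopy with the algebraic homotopies from $f_i^*m_Y$ to
  $\ph_i$.
\end{proof}

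\section{Homotopy theory of DGAs}

General references for this section are \cite{Sul}, \cite{GrMo} and \cite{FHT}.

\subsection{Quantitative obstruction theory}

A \emph{weight} is a positive function $w$ on generators such that every monomial
of $dv$ has total weight at most $w(v)$.  Set
\[\norm{\ph}_w=\max\bigl\{1,\max_v \norm{\ph(v)}^{1/w(v)}\bigr\}.\]
Since $dv$ is decomposable, $w(v)=\deg v-1$ is always a weight.  For this weight
we drop the subscript, and we have
\[\Dil(\ph) \leq \norm{\ph} \leq \max\{1,\Dil(\ph)^2\}.\]
The next lemma restates the estimates of \cite[\S3.2]{PCDF} in terms of weights.

\begin{lem} \label{lem:ext}
  Let $\ph,\psi$ be algebraic maps on a finite complex $Z$ which agree on a
  subcomplex $A$.  Let $\Phi=\ph_t+dt \wedge \eta_t$ be a homotopy rel $A$ between
  their restrictions to $\MM(k-1)$, and suppose
  $\norm{\ph}_w,\norm{\psi}_w,\norm{\Phi}_w \leq R$.  The obstruction to extending
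  $\Phi$ to $\MM(k)$ is the class of
  \[o(v)=\int_0^1 \eta_t(dv)\,dt-\psi(v)+\ph(v), \qquad v \in V_k,\]
  in $H^k(Z,A;V_k^*)$.  On generators, $\norm{o(v)} \lesssim R^{w(v)}$.  If the
  class vanishes, there is an extension with $\norm{\Phi}_w \lesssim R$.
\end{lem}
\begin{proof}
  By \eqref{eq:flow}, $o(v)$ is closed, and it is exact if an extension exists.
  Conversely, if it is exact, put
  \[\Phi(v)=\ph(v)+\int_0^t \eta_s(dv)\,ds-d\bigl(t\,Po(v)\bigr).\]
  Both estimates follow from $\norm{\Phi(dv)} \lesssim R^{w(v)}$ and Lemma
  \ref{lem:P}.
\end{proof}

The obstruction is additive under concatenation and depends only on the class of
$\Phi$ rel ends.

\subsection{Self-homotopies} \label{S:loops}

Fix $f:X \to Y$ and let $\ph=f^*m_Y$.  Let $\fg_k$ be the vector space of homology
classes of $\ph$-derivations $\eta:\MM(k) \to \Omega^{*-1}X$ with
$d\eta+\eta d=0$.  Each such $\eta$ defines a self-homotopy $\ph+dt \wedge \eta$.
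By \cite[Theorem 1.1]{Berg}, $\fg_k$ is a nilpotent Lie algebra, and this
construction identifies it, under the Campbell--Hausdorff product, with the group
of classes of self-homotopies of $\ph|_{\MM(k)}$.  There is an exact sequence of
vector spaces
\begin{equation} \label{eq:exact}
  H^{k-1}(X;V_k^*) \xrightarrow{\iota} \fg_k \to \fg_{k-1}
  \xrightarrow{\mathcal O_k} H^k(X;V_k^*), \qquad
  \mathcal O_k(\eta)(v)=[\eta(dv)].
\end{equation}
The image of $\iota$ is central, so $\fg_k$ has class less than $k$.

Call an element of $\fg_k$ \emph{integral} if it comes from
$\pi_1(\Map(X,Y_k),f)$.  The exact sequence of the fibration
$\Map(X,Y_k) \to \Map(X,Y_{k-1})$ maps to \eqref{eq:exact}, by change of
coefficients on the outer terms.  In particular, $\mathcal O_k$ sends integral
elements into a lattice which does not depend on $f$.

Integral elements form a group under the Campbell--Hausdorff product, but need not
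be closed under addition.  The following standard facts make up for this.

\begin{lem} \label{lem:nil}
  Let $\eta_1,\ldots,\eta_d$ span a real nilpotent Lie algebra of class at most
  $n$.  Let $G$ be its Campbell--Hausdorff group and $\Gamma$ the subgroup they
  generate.  There is an integer $D=D(d,n)>0$ such that:
  \begin{enumerate}[label={(\roman*)}]
  \item $D\sum u_i\eta_i \in \Gamma$ for all $u \in \ZZ^d$;
  \item every $g \in G$ has the form $\gamma h$, where $\gamma \in \Gamma$ and $h$
    is a product of at most $D$ elements $t\eta_i$ with $|t| \leq 1$.
  \end{enumerate}
\end{lem}
\begin{proof}
  For (i), work in the free nilpotent group of class $n$ on $d$ generators.  The
  Malcev coordinates of $\sum u_i\eta_i$ are rational polynomials in $u$ with no
  constant term, so they are integers when $u$ is sufficiently divisible.

  For (ii), let $G^j$ be the lower central series.  The vector space $G^j/G^{j+1}$
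  is spanned by the $j$-fold group commutators of the $\eta_i$, and multiplying
  one entry by $t$ multiplies the class of such a commutator by $t$.  Suppose
  $\gamma^{-1}gh^{-1} \in G^j$.  Expand its class in these commutators, and absorb
  the integer parts of the coefficients into $\gamma$ and the fractional parts
  into $h$.  Now $\gamma^{-1}gh^{-1} \in G^{j+1}$, and we continue.
\end{proof}

\section{The upper bound}

Let $f \simeq g:X \to Y$ be $L$-Lipschitz, with $\dim X=n$.  Put $\ph=f^*m_Y$,
$\psi=g^*m_Y$ and $K=L^2$, so that $\norm{\ph},\norm{\psi} \lesssim K$.  We
measure $\ph$-derivations by the norm
\[|\eta|=\max_v K^{1-\deg v}\norm{\eta(v)}.\]
Then
\begin{equation} \label{eq:eta}
  \norm{\ph+dt \wedge \eta} \lesssim K\max\{1,|\eta|\}, \qquad
  \norm{\eta(dv)} \lesssim K^{\deg v-1}|\eta|.
\end{equation}
Let $r_k$ be the rank of $\mathcal O_k$, and set
$N_k=\prod_{j \leq k} K^{(j-1)r_j}$.

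\begin{prop} \label{prop:span}
  For each $k \leq n+1$, the space $\fg_k$ is spanned by boundedly many integral
  classes, with representatives $\eta_1,\ldots,\eta_d$ such that the numbers
  $R_i=\max\{1,|\eta_i|\}$ satisfy
  \[R_1 \cdots R_d \lesssim N_k.\]
\end{prop}

It follows that $r_k=r_k(f)$.  For a constant map, $\eta$ vanishes on
decomposables, so $r(f)=0$ as claimed in the introduction.

\begin{proof}
  We have $\fg_1=0$.  Suppose the family has been constructed for $k-1$.  In a
  fixed basis of the integral lattice in $H^k(X;V_k^*)$, the map
  $u \mapsto \mathcal O_k(\sum u_i\eta_i)$ is given by an integer matrix $E$ of
  rank $r_k$.  By \eqref{eq:eta}, its $i$th column has norm $\lesssim K^{k-1}R_i$.

  Give $\RR^d$ the norm $|u|=(\sum R_i^2u_i^2)^{1/2}$.  Then $\ZZ^d$ has covolume
  $\prod R_i$, its nonzero vectors have norm at least $1$, and the rows of $E$
  have dual norm $\lesssim K^{k-1}$.  Choose $r_k$ independent rows.  They define
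  a map $\RR^d \to \RR^{r_k}$ with Jacobian $\lesssim K^{(k-1)r_k}$ which takes
  $\ZZ^d$ to a lattice of covolume at least $1$.  Hence $\ZZ^d \cap \ker E$ has
  covolume
  \[\lesssim K^{(k-1)r_k}\prod R_i \lesssim N_k\]
  in $\ker E$.  By Minkowski's second theorem, $\ker E$ has a basis of integer
  vectors $u^j$ with $\prod_j |u^j| \lesssim N_k$.

  Let $D$ be as in Lemma \ref{lem:nil}, and let $T$ be the order of the torsion
  subgroup of $H^k(X;\pi_k(Y))$.  The class of $D\sum_i u^j_i\eta_i$ comes from a
  loop in $\Map(X,Y_{k-1})$ whose obstruction is torsion, so the $T$th power of
  this loop lifts to $Y_k$.  In other words, $\zeta_j=TD\sum_i u^j_i\eta_i$ has an
  integral lift to $\fg_k$.

  Setting $\zeta_j(v)=-P\zeta_j(dv)$ for $v \in V_k$ gives a lift of norm
  $\lesssim |u^j|$.  It differs from an integral lift by a central element
  $\iota(c)$.  We may reduce $c$ modulo the integral lattice in
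  $H^{k-1}(X;V_k^*)$, and then represent it by forms of bounded norm.  So
  $\zeta_j$ has an integral lift of norm $\lesssim |u^j|$.

  The $\zeta_j$ span $\ker\mathcal O_k$.  Their lifts, together with the image
  under $\iota$ of a fixed integral basis of $H^{k-1}(X;V_k^*)$, form the required
  family.
\end{proof}

\begin{lem} \label{lem:cramer}
  Every $o$ in the image of $\mathcal O_k$ has a preimage $\eta$ with
  $|\eta| \lesssim K^{1-k}N_k\norm{o}$.
\end{lem}
\begin{proof}
  We may assume $r_k>0$.  Choose a nonsingular $r_k \times r_k$ submatrix of $E$
  and solve $Eu=o$ using only its columns.  Its determinant is a nonzero integer,
  so Cramer's rule gives
  \[R_i|u_i| \lesssim \norm{o}\,K^{(k-1)(r_k-1)}\prod_j R_j
  \lesssim K^{1-k}N_k\norm{o}.\]
  Take $\eta=\sum u_i\eta_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
  Define $S_1=1$ and $S_k=S_{k-1}^{k-1}N_k$.  We first construct, for each
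  $k \leq n$, a homotopy $\Phi_k$ from $\ph$ to $\psi$ on $\MM(k)$ with
  $\norm{\Phi_k} \lesssim KS_k$.

  Given $\Phi_{k-1}$, its obstruction class $o$ has norm
  $\lesssim (KS_{k-1})^{k-1}$ by Lemma \ref{lem:ext}.  Since $\ph \simeq \psi$,
  some homotopy on $\MM(k-1)$ is unobstructed.  It differs from $\Phi_{k-1}$ by a
  self-homotopy, so $-o$ lies in the image of $\mathcal O_k$.  Lemma
  \ref{lem:cramer} gives a preimage $\eta$ with $|\eta| \lesssim S_k$.  The
  concatenation of $\ph+dt \wedge \eta$ and $\Phi_{k-1}$ is unobstructed and has
  norm $\lesssim KS_k$, and Lemma \ref{lem:ext} extends it to $\Phi_k$.  There are
  no obstructions above degree $n$, so we obtain a homotopy $\Phi$ on all of $\MM$
  with $\norm{\Phi} \lesssim KS_n$.

  Next we move $\Phi$ into the class of a genuine homotopy.  For dimension
  reasons, $\fg_{n+1}$ is the group of all classes of self-homotopies of $\ph$,
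  and its integral elements come from $\pi_1(\Map(X,Y),f)$.  Let $F$ be any
  homotopy from $f$ to $g$.  By Proposition \ref{prop:span} and Lemma
  \ref{lem:nil}(ii),
  \[[F^*m_Y]=\gamma\,h\,[\Phi],\]
  where $\gamma$ is integral and $h$ is a product of boundedly many $t\eta_i$ with
  $|t| \leq 1$.  Each factor has $|t\eta_i| \lesssim N_{n+1}=N_n \leq S_n$.  By
  \eqref{eq:eta}, the genuine class $\gamma^{-1}[F^*m_Y]$ therefore has a
  representative $\Phi'$ with $\norm{\Phi'} \lesssim R$, where $R=KS_n$.

  Rescale $X$ by $R$, leaving $[0,1]$ unchanged, and triangulate the product at
  unit scale.  The norm of a $k$-form is divided by at least $R^{k-1}$, so $\Phi'$
  now has bounded dilatation, and $f$ and $g$ have bounded Lipschitz constant.
  Theorem \ref{thm:shadow} gives a homotopy with bounded Lipschitz constant.  In
  the original metric it has length $\lesssim 1$ and thickness $\lesssim R$.

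  It remains to estimate $S_n$.  We have $N_2=1$ and $\log_K N_k \leq (k-1)r(f)$,
  so
  \[\log_K S_n=\sum_{k=3}^n \frac{(n-1)!}{(k-1)!}\log_K N_k
  \leq (n-1)!\,r(f)\sum_{j=1}^{n-2}\frac{1}{j!} \leq \frac{n!}{2}\,r(f).\]
  Hence $R \leq L^{2+n!\,r(f)}$.
\end{proof}

\section{Lower bounds}

\subsection{Lipschitz constants of homotopies}

The rational Hurewicz map is injective in degrees at most $n$ if and only if $d=0$
on $\MM(n)$.

\begin{proof}[Proof of Theorem \ref{B}]
  For completeness we first recover the result of \cite{CDMW}.  If $d=0$ on
  $\MM(n)$, then the formula
  \[\Phi(v)=(1-t)\ph(v)+t\psi(v)+dt \wedge P(\psi(v)-\ph(v))\]
  defines a homotopy of dilatation $\lesssim L$.  In the proof of Proposition
  \ref{prop:span} we have $E=0$ and $\zeta_j(dv)=0$, so the $\eta_i$ can be chosen
  to take generators to forms of bounded norm.  The corrected homotopy $\Phi'$
  then also has dilatation $\lesssim L$, and Theorem \ref{thm:shadow} applies.

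  Otherwise, let $k \leq n$ be the least degree with $dV_k \neq 0$.  The
  generators $u_i$ of degree less than $k$ are closed.  Choose $v \in V_k$ with
  $dv=Q \neq 0$, and a monomial $u_{i_0}u_{i_1}\cdots u_{i_\ell}$ of $Q$ with as
  few factors as possible.  Set
  \[a_j=\deg u_{i_j}, \qquad a=a_1, \qquad p=a_0-1, \qquad
  T=S^{a_1} \times \cdots \times S^{a_\ell}=S^a \times T'.\]
  Then $\dim T=k-p<k$.  We write $[T]$ for the top cohomology class, and likewise
  for its factors.

  For some integer $D>0$ there is a map $w:T \to Y$ with
  \[w^*[u_i]=D\sum_{j \geq 1,\ i_j=i} [S^{a_j}].\]
  Indeed, a common multiple of the $[u_i]$ defines a map from $Y$ to a product of
  integral Eilenberg--MacLane spaces whose fiber has finite homotopy groups below
  degree $k$.  Each successive obstruction to lifting a map from $T$ is killed by
  precomposing with a self-map of $T$ which has the same, sufficiently divisible,
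  degree on every factor.

  Let $\partial_i$ be the left derivative with respect to $u_i$.  Every monomial
  of $\partial_iQ$ has at least $\ell$ factors, so
  $w^*[\partial_iQ]=c_i[T]$, where $c_i=0$ unless $\deg u_i=p+1$.  The only such
  monomial with nonzero pullback is $u_{i_1}\cdots u_{i_\ell}$, so
  $c_{i_0} \neq 0$.

  Now fix $m$.  Take the wedge of two $a$-spheres $\iota,\iota'$ and of
  $p$-spheres $\sigma_1,\ldots,\sigma_m$.  Form $X'$ by attaching $(a+p)$-cells
  along the Whitehead products
  \[[\sigma_1,\iota] \quad\text{and}\quad
  [\sigma_j,\iota]+[\sigma_{j-1},\iota'], \quad 2 \leq j \leq m.\]
  The complex $X=X' \times T'$ has dimension $k$ and total Betti number
  $2^{\ell-1}(2m+3)$.  Let $e_1,\ldots,e_m$ be the basis of $H^k(X)$ dual to its
  top cells.

  Collapsing the $\sigma_j$ extends to a fixed map $X' \to S^a \vee S^a$.  So for
  each integer $L$ there is an $O(L)$-Lipschitz map $h:X' \to S^a$ which collapses
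  the $\sigma_j$ and has degrees $1$ and $-L^a$ on $\iota$ and $\iota'$.  Put
  $f=w \circ (h \times \id)$, $\ph=f^*m_Y$ and $\tau=(h \times \id)^*[T]$.  With
  suitable orientations, every $b \in H^p(X;\RR)$ satisfies
  \begin{equation} \label{eq:cup}
    b \smile \tau=\sum_{j=1}^m (b_j-L^ab_{j-1})e_j,
    \qquad\text{where } b_j=b(\sigma_j),\ b_0=0.
  \end{equation}

  Let $\eta$ be the $\ph$-derivation of $\MM(k-1)$ which sends $u_{i_0}$ to a
  closed form with periods $b_j=L^{a(j-1)}$ and the other generators to zero.  For
  $v' \in V_k$, the class $w^*[\partial_{i_0}dv']$ has top degree; call it
  $c(v')[T]$.  By \eqref{eq:cup}, $\mathcal O_k(\eta)(v')=c(v')e_1$.  Fix a form
  $\omega$ representing $e_1$, and define $\psi$ to agree with $\ph$ on $\MM(k-1)$
  and to satisfy
  \[\psi(v')=\ph(v')+c(v')\omega, \qquad v' \in V_k.\]
  Then $\Dil(\psi) \lesssim L$, and by Lemma \ref{lem:ext} the self-homotopy
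  $\ph+dt \wedge \eta$ extends to a homotopy from $\ph$ to $\psi$.

  Apply Lemma \ref{lem:reduce} to $\ph$ and $\psi$.  An $R$-Lipschitz homotopy
  between the resulting maps gives an algebraic homotopy $\ph_t+dt \wedge \eta_t$
  from $\ph$ to $\psi$ of dilatation $\lesssim R+L$.  On $\MM(k-1)$ it is a
  self-homotopy, and since $d=0$ there, its class is represented by
  $\bar\eta(u_i)=\int_0^1 \eta_t(u_i)\,dt$.  Because it extends over $v$,
  \[\Bigl(\sum_i c_i[\bar\eta(u_i)]\Bigr) \smile \tau
  =\mathcal O_k(\bar\eta)(v)=c_{i_0}e_1.\]
  By \eqref{eq:cup}, the class in parentheses has period $c_{i_0}L^{a(m-1)}$ on
  $\sigma_m$.  Therefore $L^{a(m-1)} \lesssim (R+L)^{p+1}$.  For large $m$ this
  gives $\lambda(X,Y) \geq a(m-1)/(p+1)$.  The matching upper bound is Theorem
  \ref{A}.
\end{proof}

\subsection{Thickness} \label{S:thick}

Let $\LL=\pi_*(\Omega Y) \otimes \QQ$ be the homotopy Lie algebra, whose bracket
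is dual to the quadratic part of $d$.  Consider the following condition.
\begin{itemize}
\item[$(*)$] There are $\beta \in \LL_p$ and $\gamma \in \LL_q$, with
  $p,q \geq 2$, such that the operator $\ad_\gamma\ad_\beta$ on $\LL$ is not of
  the form $\ad_\delta$ with $\delta \in \LL_{p+q}$.
\end{itemize}

\begin{thm} \label{thm:star}
  If $Y$ satisfies $(*)$, then there are an integer $n$ and simply connected
  finite $n$-complexes $X_m$, of total Betti number $O(m)$, such that
  $\theta(X_m,Y) \geq (m-1)/(2n-2)$ for all $m \geq 2n$.
\end{thm}

Together with Theorem \ref{A} and the next lemma, this proves the first sentence
of Theorem \ref{C}(i).  The second is explained in the remarks at the end of the
section.

\begin{lem}
  Every rationally hyperbolic $Y$ satisfies $(*)$.
\end{lem}
\begin{proof}
  Suppose $(*)$ fails.  Then $\ad_\gamma\ad_\beta$ is a derivation for all
  $\beta,\gamma \in \LL_{\geq 2}$.  Suppressing Koszul signs, as we may in a
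  multilinear identity, this says that
  \[[[\beta,x],[\gamma,y]]+[[\gamma,x],[\beta,y]]=0.\]
  So on $\LL_{\geq 2}$ the expression $[[x_1,x_2],[x_3,x_4]]$ changes sign under
  the transpositions $(12)$, $(34)$ and $(13)$, which generate the symmetric
  group.  It is therefore fixed by the even permutation $(13)(24)$.  But it also
  changes sign under this permutation, so it vanishes.  Thus $\LL_{\geq 2}$ is
  solvable, and hence so is $\LL$.  For a simply connected finite complex, the sum
  of all solvable ideals of $\LL$ is finite-dimensional \cite{FHJLT}, so $Y$ is
  elliptic.
\end{proof}

The proof of Theorem \ref{thm:star} has three steps.  We find a high mountain pass
in a finite-dimensional model, show that such a pass is also an obstacle for
differential forms, and then realize it by genuine maps.

\subsubsection*{A finite-dimensional mountain pass}

Let $\mathcal A=\mathcal C \oplus \mathcal J$ be a finite-dimensional connected
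graded commutative $\RR$-algebra with $d=0$, where $\mathcal C$ is a subalgebra
and $\mathcal J$ is an ideal with $\mathcal J^2=0$.  Any graded linear map
$V \to \mathcal J$ defines a homomorphism $\MM \to \mathcal A$.  Placing $\LL_i$
in degree $-i$, we identify these maps with elements of
$(\mathcal J \otimes \LL)^1$.  The nilpotent Lie algebra
$(\mathcal C \otimes \LL)^0$ acts on this space by the bracket.

\begin{lem} \label{lem:orbit}
  The homomorphisms $\MM \to \mathcal A$ homotopic to
  $x \in (\mathcal J \otimes \LL)^1$ are exactly the points of its orbit under
  $\exp\bigl((\mathcal C \otimes \LL)^0\bigr)$.
\end{lem}
\begin{proof}
  A homotopy satisfies $\dot x_t(v)=\eta_t(dv)$.  Each term on the right contains
  a factor $x_t(v')$ with $\deg v'<\deg v$, so by induction
  $x_t(V) \subset \mathcal J$.  Since $\mathcal J^2=0$, only the quadratic part of
  $dv$ and the $\mathcal C$-component $\eta'_t$ of $\eta_t$ contribute.  With the
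  usual sign conventions the equation becomes $\dot x_t=[\eta'_t,x_t]$.  Its
  solutions stay in one orbit, and those with constant $\eta'_t$ reach every point
  of that orbit.
\end{proof}

Take $\beta$ and $\gamma$ as in $(*)$.  Since $\LL_{p+q}$ is finite-dimensional,
there are finitely many homogeneous $\alpha_j \in \LL$ for which the equations
$[\gamma,[\beta,\alpha_j]]=[\delta,\alpha_j]$ have no common solution $\delta$.
Let $\Xi$ be a rational vector space with a basis $\xi_j$ of degrees
$\deg\alpha_j+1$, and set
\[\alpha=\sum_j \xi_j \otimes \alpha_j \in \Xi \otimes \LL.\]
Choose a functional $\ell$ on $\Xi \otimes \LL$ which vanishes on
$[\LL_{p+q},\alpha]$ but not on $[\gamma,[\beta,\alpha]]$.  The bilinear form
\[\langle b,c \rangle=\ell\bigl([c,[b,\alpha]]\bigr)\]
on $\LL_p \times \LL_q$ has some rank $N \geq 1$.  It depends on $b$ only through
$[b,\alpha]$.  By the Jacobi identity and the choice of $\ell$, it also depends on
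$c$ only through $[c,\alpha]$.  Choose $\beta_1,\ldots,\beta_N \in \LL_p$ and
$\gamma_1,\ldots,\gamma_N \in \LL_q$ such that
$(\langle \beta_i,\gamma_j \rangle)$ is the identity matrix $I$.

Let $C$ be the graded commutative $\QQ$-algebra generated by $s_i^\pm$ of degree
$p$ and $t_i^\pm$ of degree $q$, for $1 \leq i \leq N$, with the following
relations: the product of any two $s$'s or any two $t$'s is zero, and
\[s_i^+t_j^+=s_i^-t_j^- \quad\text{for all }i,j.\]
Put $J=C \otimes \Xi$ and $H=C \oplus J$, with $J^2=0$.  Let $n$ be the top degree
of $H$.  Finally, define
\[b_\pm=\sum_i s_i^\pm \otimes \beta_i, \qquad
c_\pm=\sum_i t_i^\pm \otimes \gamma_i, \qquad
x_\pm(\epsi)=\epsi\alpha+[b_\pm,\alpha]+[c_\pm,\alpha].\]

\begin{lem} \label{lem:pass}
  For real $\epsi \neq 0$, the homomorphisms
  $x_\pm(\epsi):\MM \to H \otimes \RR$ are homotopic.  Every continuous path
  joining them within their homotopy class contains a point of norm
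  $\gtrsim 1/|\epsi|$ in $J \otimes \LL \otimes \RR$.
\end{lem}
\begin{proof}
  By the relations in $C$, the element $z_0=[c_\pm,[b_\pm,\alpha]]$ does not
  depend on the sign.  Hence
  \begin{equation} \label{eq:gauge}
    x_\pm(\epsi)=\exp(c_\pm/\epsi)\exp(b_\pm/\epsi)\,(\epsi\alpha-z_0/\epsi),
  \end{equation}
  which proves the first claim.  Every element of the group has the form
  $\exp(\delta/\epsi)\exp(c/\epsi)\exp(b/\epsi)$, where
  $b=\sum_{i,\pm} s_i^\pm \otimes b_i^\pm$,
  $c=\sum_{i,\pm} t_i^\pm \otimes c_i^\pm$ and
  $\delta \in C^{p+q} \otimes \LL_{p+q} \otimes \RR$.  So the points of the orbit
  are
  \[x=\epsi\alpha+[b,\alpha]+[c,\alpha]+z, \qquad
  z=\epsi^{-1}\bigl([c,[b,\alpha]]-z_0\bigr)+[\delta,\alpha].\]
  Consider the $2N \times 2N$ matrix
  \[G=\begin{pmatrix} G^{++} & G^{+-} \\ G^{-+} & G^{--} \end{pmatrix}, \qquad
  G^{+-}_{ij}=\langle b_i^+,c_j^- \rangle, \text{ and so on.}\]
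  It has rank at most $N$.  It is a bilinear function of $[b,\alpha]$ and
  $[c,\alpha]$, and so a continuous function of $x$.  Applying $\ell$ to the
  coefficients of the monomials $s_i^+t_j^-$, $s_i^-t_j^+$ and $s_i^+t_j^+$ in $z$
  gives, in operator norm,
  \[\Delta:=\max\bigl\{\norm{G^{+-}},\norm{G^{-+}},\norm{G^{++}+G^{--}-I}\bigr\}
  \lesssim |\epsi|\,\norm{z}.\]

  We have $G^{--}=0$ at $x_+$ and $G^{--}=I$ at $x_-$, so $\norm{G^{--}}=1/2$
  somewhere on the path.  Suppose that $\Delta \leq 1/4$ at that point.  Then
  $G^{++}$ is invertible and its inverse has norm at most $4$.  Since
  $\rk G \leq N$, it follows that $G^{--}=G^{-+}(G^{++})^{-1}G^{+-}$, which has
  norm at most $1/4$.  This is a contradiction, so $\Delta>1/4$ and
  $\norm{z} \gtrsim 1/|\epsi|$.
\end{proof}

\subsubsection*{From forms to a finite-dimensional model}

Let $\mu:B \to \Omega^*X$ be a quasi-isomorphism from a DGA which is
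finite-dimensional in each degree.  Fix norms on the $B^k$, and define $\norm{y}$
for $y:\MM(n) \to B$ as before, using the weight $\deg v-1$.

\begin{lem} \label{lem:lift}
  Let $y_0,y_1:\MM(n) \to B$, and let $\ph_t$ be the slices of an algebraic
  homotopy from $\mu y_0$ to $\mu y_1$.  Suppose that $\norm{y_0}$, $\norm{y_1}$
  and all the $\norm{\ph_t}$ are at most $R$.  Then $y_0$ and $y_1$ are joined by
  a continuous path of mutually homotopic homomorphisms $y_t$ with
  $\norm{y_t} \lesssim R$.
\end{lem}
\begin{proof}
  Give $B^* \oplus \Omega^{*-1}X$ the differential
  $\mathbf d(b,\omega)=(db,\mu b-d\omega)$.  There is a bounded linear map $h$ on
  its cocycles with $\mathbf dh=\id$.  Indeed, for a cocycle $(b,\omega)$, choose
  $b'$ linearly in $b$ with $db'=b$.  Choose a cocycle $b''$, linearly in the
  cohomology class of $\mu b'-\omega$, such that $\mu b''$ represents that class.
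  Then set $h(b,\omega)=(b'-b'',P(\mu b'-\omega-\mu b''))$.

  By induction on degree we construct $y_t$ together with an algebraic homotopy
  $\Psi_t$ from $\ph_t$ to $\mu y_t$, with time variable $s$.  Both will have norm
  $\lesssim R$ and be continuous in $t$ for the supremum norm, and $\Psi_0$ and
  $\Psi_1$ will be constant homotopies.  For the next generator $v$, consider the
  cocycle
  \[o_t=\Bigl(y_t(dv),\ \ph_t(v)+{\textstyle\int_0^1}\Psi_t(dv)\Bigr),\]
  where the integral is along the $s$-direction.  It has norm
  $\lesssim R^{\deg v-1}$, and $o_i=\mathbf d(y_i(v),0)$ for $i=0,1$.  Thus the
  elements $e_i=(y_i(v),0)-h(o_i)$ are cocycles.  Define
  \begin{align*}
    (y_t(v),c_t) &= h(o_t)+(1-t)e_0+te_1, \\
    \Psi_t(v) &= \ph_t(v)+{\textstyle\int_0^s}\Psi_t(dv)+d(sc_t).
  \end{align*}
  Since $\mathbf d(y_t(v),c_t)=o_t$, these extend the homomorphisms, and $dc_t$ is
  continuous in $t$ and satisfies the required bound.  At $t=0,1$ we recover the
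  given $y_i(v)$, and $c_i=0$.  This completes the induction.  Finally,
  $\mu y_t \simeq \ph_t \simeq \mu y_0$ implies $y_t \simeq y_0$.
\end{proof}

\subsubsection*{Making $\epsi$ small}

\begin{proof}[Proof of Theorem \ref{thm:star}]
  Let $\mathbb F=\QQ(2^{1/m})$, and consider the graded $\QQ$-algebra
  \[A=\QQ \oplus (\mathbb F \otimes_\QQ H^{>0})\]
  with zero differential.  It has $A^1=0$, top degree $n$, and dimension $O(m)$.
  So it is a rational model of a simply connected finite $n$-complex $X=X_m$.  The
  inclusion $\mathbb F \subset \RR$ induces an algebra homomorphism
  $\sigma:A \otimes \RR \to H \otimes \RR$.

  Let $L$ be an integer.  The $(L+1)^m$ numbers $\sum_{i<m} k_i2^{i/m}$ with
  $0 \leq k_i \leq L$ are distinct and lie in an interval of length $\lesssim L$.
  Subtracting the closest two gives a nonzero $\epsi \in \ZZ[2^{1/m}]$ with
  coefficients bounded by $L$ and with
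  \[|\epsi| \lesssim L^{1-m}.\]
  The formula for $x_\pm(\epsi)$ now defines elements of
  $(\mathbb F \otimes J \otimes \LL)^1$, that is, homomorphisms
  $\MM \to A \otimes \RR$.  They have coordinates $\lesssim L$, and they are
  homotopic by \eqref{eq:gauge} and Lemma \ref{lem:orbit}.

  We claim that there is an integer $D>0$, independent of $\epsi$, such that the
  class of $Dx_+(\epsi)$ is realized by a map $X \to Y$.  The subalgebra
  $\QQ \oplus (\mathbb F \otimes J) \subset A$ is a model of a finite wedge of
  spheres $\Sigma$, and its inclusion is realized by a map $X \to \Sigma_\QQ$.
  Since $\Sigma_\QQ$ is a telescope of copies of $\Sigma$ and $X$ is compact, this
  factors up to homotopy through a map $u$ from $X$ to one of these copies.  The
  composites of $u$ with maps $\Sigma \to Y$ realize a full lattice in the
  rational vector space $(\mathbb F \otimes J \otimes \LL)^1$.  All the
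  $x_+(\epsi)$ lie in one finitely generated subgroup of this space, which proves
  the claim.  By linearity of the action, $Dx_+(\epsi) \simeq Dx_-(\epsi)$.

  Let $B$ be a real minimal model of $X$, with quasi-isomorphisms
  $\mu:B \to \Omega^*X$ and $\pi:B \to A \otimes \RR$.  The map $\pi$ is
  surjective with acyclic kernel.  Using a linear section of $\pi$ and a linear
  contraction of its kernel, we lift $Dx_\pm(\epsi)$, one generator at a time, to
  homomorphisms $y_\pm:\MM \to B$ with $\norm{y_\pm} \lesssim L$ on $\MM(n)$.  In
  particular $\Dil(\mu y_\pm) \lesssim L$, so Lemma \ref{lem:reduce} gives two
  homotopic $O(L)$-Lipschitz maps $X \to Y$.

  Suppose they are joined by a homotopy of thickness $R$.  Then $\mu y_+$ and
  $\mu y_-$ are joined by an algebraic homotopy with
  $\norm{\ph_t} \lesssim (R+L)^2$.  Let $y_t$ be the path given by Lemma
  \ref{lem:lift}.  Then $D^{-1}\sigma\pi y_t$ is a path as in Lemma
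  \ref{lem:pass}; generators above degree $n$ play no role, since $H$ vanishes
  there.  Its coordinates are $\lesssim (R+L)^{2(n-1)}$.  Therefore
  \[(R+L)^{2n-2} \gtrsim 1/|\epsi| \gtrsim L^{m-1},\]
  which proves the theorem.
\end{proof}

\begin{rmks}
  \leavevmode
  \begin{enumerate}[leftmargin=*,label={(\alph*)}]
  \item For $Y=S^3 \vee S^3$, the Lie algebra is free on
    $\iota_1,\iota_2 \in \LL_2$.  We can take $\beta=\gamma=\iota_1$ and the
    single element $\alpha_1=\iota_2$, which gives $n=7$.  On the other hand
    $\MM(6)$ is two-stage, so $\theta_Y(6,b) \leq 4/3$ by Proposition
    \ref{prop:two} below.
  \item The elliptic space with generators $x,y,z,w$ of degrees $3,3,5,7$ and
    $dz=xy$, $dw=xz$ satisfies $(*)$, with $\beta=\gamma$ dual to $x$.  So
    ellipticity alone does not imply Gromov's conjecture.
  \item The domains can be taken to be closed simply connected manifolds of a
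    fixed dimension.  The double of a regular neighborhood of $X_m$ in
    $\RR^{2n+1}$ retracts to $X_m$ and has twice its total Betti number.
  \end{enumerate}
\end{rmks}

\section{Two-stage targets}

A minimal algebra is \emph{two-stage} if its generators can be chosen so that
$V=V' \oplus V''$, where $dV'=0$ and $d$ embeds $V''$ in $\bigwedge V'$.  In this
section we use the weight
\[w(u)=\deg u \quad (u \in V'), \qquad w(v)=\deg v+1 \quad (v \in V'').\]

\subsection{Straightening homotopies}

\begin{prop} \label{prop:two}
  Suppose $\dim X=n$ and $\MM(n)$ is two-stage.  Let $F$ be a homotopy between
  $L$-Lipschitz maps $f,g:X \to Y$.  Then $F^*m_Y$ is homotopic rel ends to an
  algebraic homotopy whose slices satisfy $\norm{\ph_t}_w \lesssim L$ on $\MM(n)$.
  Consequently $f$ and $g$ are joined by a homotopy of thickness
  $\lesssim L^{4/3}$.
\end{prop}
\begin{proof}
  We deform $\Phi=F^*m_Y=\ph_t+dt \wedge \eta_t$ rel ends, first on $V'$ and then
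  on $V''$.  Each deformation extends to the remaining generators by homotopy
  lifting.

  For a generator $u_i \in V'$, the closed form $\Phi(u_i)$ is cohomologous rel
  ends to
  \[(1-t)\ph_0(u_i)+t\ph_1(u_i)+dt \wedge \bar\eta_i, \qquad
  \bar\eta_i=\int_0^1 \eta_t(u_i)\,dt.\]
  So we may assume it equals this form.  Write $\bar\eta_i=\chi_i+\zeta_i$, where
  $\chi_i=P(\ph_1(u_i)-\ph_0(u_i))$ has norm $\lesssim L^{\deg u_i}$ and $\zeta_i$
  is closed.

  For a generator $v \in V''$, let $Q=dv$ and $b_t=\ph_t(v)$.  By \eqref{eq:flow},
  \[\dot b_t=d\eta_t(v)+E_t+\sum_i \zeta_i \wedge \ph_t(\partial_iQ), \qquad
  E_t=\sum_i \chi_i \wedge \ph_t(\partial_iQ).\]
  Here $\norm{E_t} \lesssim L^{w(v)}$.  We have no bound on the $\zeta_i$, but
  $\ph_t(\partial_iQ)-\ph_0(\partial_iQ)=d\int_0^t \eta_s(\partial_iQ)\,ds$.
  Hence
  \[b_t=b_0+\int_0^t E_s\,ds+t\kappa+d\gamma_t,\]
  where $\kappa=\sum_i \zeta_i \wedge \ph_0(\partial_iQ)$ and $\gamma_t$ is a
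  smooth family with $\gamma_0=0$.  The form $\gamma_t-t\gamma_1$ on
  $X \times [0,1]$ vanishes at the ends.  Subtracting its differential from
  $\Phi(v)$ replaces $b_t$ by
  \[(1-t)b_0+tb_1+\int_0^t E_s\,ds-t\int_0^1 E_s\,ds,\]
  which has norm $\lesssim L^{w(v)}$.  This proves the first claim.

  Generators in $V''$ have degree at least $3$, and the slices vanish above degree
  $n$, so $\Dil(\ph_t) \lesssim L^{4/3}$.  Stretch the time interval to $[0,T]$,
  where the integer $T$ is so large that all the $dt$-components have norm at most
  $1$.  Now apply Theorem \ref{thm:shadow}, whose constant does not depend on $T$.
\end{proof}

This proves the first half of Theorem \ref{D}.

\subsection{Formal elliptic spaces}

Let $Y$ be formal and rationally elliptic.  By a theorem of F\'elix and Halperin
\cite{FH}, $\MM$ is two-stage, with $H^*(Y;\RR)=\bigwedge V'/(dV'')$.  For
$R \geq 2$, write $R^+$ for a quantity bounded by $CR(\log R)^c$, with constants
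that may change from line to line.  We use two results of Berdnikov, Guth and
Manin, which hold for every formal $Y$.
\begin{enumerate}[label={(F\arabic*)}]
\item Nullhomotopic $R$-Lipschitz maps from a fixed finite complex to $Y$ have
  $R^+$-Lipschitz nullhomotopies \cite[Theorem B]{BGM}.
\item For $q$ in an increasing geometric progression, there are $q^+$-Lipschitz
  maps $\rho_q:Y \to Y$ which induce multiplication by $q^k$ on $H^k(Y;\RR)$ for
  all $k$ \cite[\S3]{BGM}.
\end{enumerate}
They allow us to replace dilatation by $\norm{\cdot}_w$, in the spirit of the
weighted estimates for scalable spaces in \cite{scal}.

\begin{lem} \label{lem:bubble}
  Suppose $\vartheta \in \pi_k(Y) \otimes \RR$ satisfies
  $|\vartheta(v)| \leq R^{w(v)}$ for all generators $v \in V_k$.  Then $\vartheta$
  is represented by an algebraic map on $D^k$ of dilatation $R^+$ which vanishes
  near the boundary.
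\end{lem}
\begin{proof}
  By juxtaposing boundedly many disks, we may assume $\vartheta$ is a multiple of
  the dual of one generator $v$.  Fix a map $(D^k,\partial D^k) \to (Y,*)$,
  constant near the boundary, which represents a positive integer multiple of this
  dual vector.  If $v \in V'$, precompose it with an $O(R)$-Lipschitz map of
  degree at least $R^k$.

  If $v \in V''$, postcompose it with $\rho_q$, where $R \leq q \lesssim R$.  This
  multiplies its class by $q^{k+1}$.  Indeed, we can choose the model of $\rho_q$
  so that $\rho_q^*u=q^{\deg u}u$ on $V'$.  Then for each $v' \in V''_k$ the
  element $\rho_q^*v'-q^{k+1}v'$ is closed.  It therefore lies in
  $\bigwedge V'+d\MM$, and its linear part lies in $V'$.

  In both cases we have represented at least $R^{w(v)}$ times the dual vector,
  with dilatation $R^+$.  To obtain the exact multiple, compose with the
  endomorphism of $\MM$ which multiplies each generator $v'$ by $s^{w(v')}$, for a
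  suitable $s \in [0,1]$, and reflect the disk if necessary.
\end{proof}

\begin{lem} \label{lem:weighted}
  Let $(Z,A)$ be a simplicial pair with the standard metric, and let $\Phi$ be an
  algebraic map on $Z$ with $\norm{\Phi}_w \leq R$ and $\Dil(\Phi|_A) \leq R$.
  Then $\Phi$ is homotopic rel $A$ to an algebraic map of dilatation $R^+$, after
  subdividing the simplices of $Z$ according to finitely many patterns.  The
  constants and patterns depend only on $Y$ and $\dim Z$.
\end{lem}
\begin{proof}
  We induct on the skeleta of the original triangulation, making a fixed
  subdivision at each step.  Assume that $\norm{\Phi}_w \leq R^+$ and that $\Phi$
  has dilatation $R^+$ on $A \cup Z^{(k-1)}$.  This holds for $k=2$, since all
  generators have degree at least $2$.

  Let $\Delta$ be a $k$-simplex outside $A$.  The restriction
  $\Phi|_{\partial\Delta}$ is algebraically nullhomotopic.  By Theorem
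  \ref{thm:shadow}, a homotopy of dilatation $R^+$ joins it to the pullback of a
  nullhomotopic $R^+$-Lipschitz map $\partial\Delta \to Y$.  Place this homotopy
  on a collar and fill in the rest of $\Delta$ using (F1).  We obtain an algebraic
  map $\Psi$ on $\Delta$ of dilatation $R^+$ which agrees with $\Phi$ on the
  boundary.

  Now build a homotopy rel $\partial\Delta$ from $\Phi|_\Delta$ to $\Psi$ using
  Lemma \ref{lem:ext}.  The only obstruction is their difference class
  \[\vartheta \in H^k(\Delta,\partial\Delta;V_k^*)=\pi_k(Y) \otimes \RR,\]
  and the lemma gives $|\vartheta(v)| \leq (R^+)^{w(v)}$.  Make $\Psi$ vanish on a
  ball of fixed size, by precomposing with a fixed self-map of $\Delta$, and
  cancel $\vartheta$ there using Lemma \ref{lem:bubble}.  The new $\Psi$ still has
  dilatation $R^+$, and Lemma \ref{lem:ext} now joins it to $\Phi|_\Delta$ by a
  homotopy of $w$-norm $R^+$.

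  Together with $\Phi$, these homotopies define an algebraic map on
  $Z \times \{0\} \cup (A \cup Z^{(k)}) \times [0,1]$.  Pull it back along a
  piecewise linear retraction of $Z \times [0,1]$ built from a fixed model in each
  dimension.  The restriction to $Z \times \{1\}$ has $w$-norm $R^+$, and
  dilatation $R^+$ on $A \cup Z^{(k)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(ii)]
  Take the homotopy given by Proposition \ref{prop:two} and stretch it in time as
  before.  This gives an algebraic map on $X \times [0,T]$ of $w$-norm
  $\lesssim L$, which lies in the class rel ends of a genuine homotopy.  By Lemma
  \ref{lem:weighted} we may assume it has dilatation $L^+$, with constants
  independent of $T$.  Theorem \ref{thm:shadow} then gives an $L^+$-Lipschitz map
  $X \times [0,T] \to Y$ joining $f$ to $g$.
\end{proof}

\subsection{A two-stage space with superlinear thickness}

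It remains to prove the second half of Theorem \ref{D}.  Number the factors of
$(S^3)^3$ by $0,1,2$.  For $i=1,2$, pull back the unit tangent bundle of $S^6$
along the map to the smash product of factors $0$ and $i$.  Let $Y$ be the fiber
product of these two $S^5$-bundles.  It is a closed $19$-manifold with minimal
model
\[\bigl\langle x_0^{(3)},x_1^{(3)},x_2^{(3)},y_1^{(5)},y_2^{(5)} \bigm|
dx_i=0,\ dy_i=x_0x_i \bigr\rangle.\]
Let $X=\mathbb{C}P^2 \times S^3 \times S^3$, and let $c$, $\xi_1$, $\xi_2$ be
forms representing the generators of the cohomology rings of its factors.  We omit
wedge signs.

Consider algebraic maps $x_i \mapsto a_i$, $y_i \mapsto b_i$ with $a_0=d\alpha$
and $a_i=\xi_i+d\alpha_i$ for $i=1,2$.  The forms $b_i-\alpha a_i$ are closed; let
$e_i \in H^5(X;\RR)$ be their classes.  Changing $\alpha$ moves $(e_1,e_2)$ by an
arbitrary multiple of $(c\xi_1,c\xi_2)$.  Modulo this line, $(e_1,e_2)$ is a
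complete homotopy invariant of such maps.  It is invariant because $\alpha$
extends to a primitive over any homotopy.  It is complete because shrinking
$\alpha$, $\alpha_1$ and $\alpha_2$ to zero, while keeping $b_i-\alpha a_i$ fixed,
deforms the map to $(0,\xi_1,\xi_2,b_1-\alpha a_1,b_2-\alpha a_2)$.

\begin{lem} \label{lem:eleven}
  If such a map has dilatation at most $R$, where $R \geq 1$, and $\alpha=Pa_0$,
  then $\bigl|\int_X e_1e_2\bigr| \lesssim R^{11}$.
\end{lem}
\begin{proof}
  Take $\alpha_1=P(a_1-\xi_1)$.  Then $\alpha$, $\alpha_1$ and the $a_i$ have norm
  $\lesssim R^3$, and the $b_i$ have norm at most $R^5$.  In the expansion of
  $(b_1-\alpha\xi_1-\alpha\,d\alpha_1)(b_2-\alpha a_2)$, every term except
  $\alpha^2\,d\alpha_1\,a_2$ has norm $\lesssim R^{11}$.  For that term, integrate
  by parts twice and use $a_0a_2=db_2$:
  \[\int_X \alpha^2\,d\alpha_1\,a_2=-2\int_X \alpha\alpha_1\,db_2
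  =2\int_X d(\alpha\alpha_1)\,b_2=O(R^{11}). \qedhere\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{D}]
  Since $S^5$ is rationally an Eilenberg--MacLane space, some map $X \to S^5$
  pulls the top class back to a nonzero multiple of $c\xi_1$.  Pulling back
  suitable $2$-forms from $S^5$, we get $\beta,\beta' \in \Omega^2X$ with
  $d\beta\,d\beta'=0$ and $[\beta\,d\beta']=-[c\xi_1]$.  Define $\ph_0$ by
  \[a_0=L^3d\beta, \qquad a_1=\xi_1+L^3d\beta', \qquad a_2=\xi_2, \qquad
  b_i=L^3\beta\xi_i.\]
  It has dilatation $\lesssim L$, and the choice $\alpha=L^3\beta$ gives
  $(e_1,e_2)=(L^6c\xi_1,0)$.  Exchanging the indices $1$ and $2$ and changing a
  sign, we get $\ph_1$ with $(e_1,e_2)=(0,-L^6c\xi_2)$.  These agree modulo the
  line, so $\ph_0 \simeq \ph_1$.

  This class is realized by a genuine map for arbitrarily large $L$.  Indeed, the
  bundle $Y$ is trivial over $\{*\} \times S^3 \times S^3$, and we can map $X$ to
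  $S^3 \times S^3 \times S^5 \times \{*\} \subset Y$ using the projection and a
  multiple of the map to $S^5$.

  Apply Lemma \ref{lem:reduce}.  A homotopy of thickness $R$ between the resulting
  $O(L)$-Lipschitz maps gives an algebraic homotopy from $\ph_0$ to $\ph_1$ whose
  slices have dilatation $\lesssim R+L$.  Using $\alpha=Pa_0$ for each slice, we
  get
  \[(e_1,e_2)=\bigl(\tau c\xi_1,\ (\tau-L^6)c\xi_2\bigr),\]
  where $\tau$ varies continuously from $L^6+O(L^3)$ to $O(L^3)$.  When
  $\tau=L^6/2$, Lemma \ref{lem:eleven} gives $L^{12} \lesssim (R+L)^{11}$.  Hence
  $R \gtrsim L^{12/11}$ for large $L$.
\end{proof}

\end{document}
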